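\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Lv}{\mathcal{L}_v}
\newcommand{\PS}[1]{[\![#1]\!]}
\newcommand{\LS}[1]{(\!(#1)\!)}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dlog}{\operatorname{dlog}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Tarski's exponential function problem\\ for the Artin--Hasse exponential modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

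\begin{document}
\maketitle

\begin{abstract}
Let $E$ be the reduction modulo $p$ of the Artin--Hasse exponential. We prove that the completed algebraic closure of $\F_p\LS{t}$, with its valuation, the parameter $t$ and the function $E$, has a decidable first-order theory. This is an unconditional counterpart in characteristic $p$ of the theorems of Macintyre--Wilkie and Mariaule. We also prove two results over local fields: i) there is an algorithm that decides whether a system of polynomial equations in $t$, $z_i$ and $E(z_i)$ has a solution in $t\F_q\PS{t}$, and ii) the existential theory of $\F_q\LS{t}$ with $E$ is decidable. The proofs rest on an identity test for power series built from $E$, which we derive from a Schanuel inequality.
\end{abstract}

\section{Introduction}

Fix a prime $p$. The Artin--Hasse series
\[
E_p(X)=\exp\Big(\sum_{n\ge 0}\frac{X^{p^n}}{p^n}\Big)
\]
has $p$-integral coefficients, so it has a reduction $E\in\F_p\PS{X}$. In a complete valued field of characteristic $p$, the series $E$ maps the maximal ideal $\m$ bijectively onto $1+\m$, and it is the usual substitute for the exponential function. Kramer-Miller \cite{KM} proved that $E$ is transcendental, which settled a question of Thakur, and gave criteria for the algebraic independence of its values at polynomials. He asked what the relations among values of $E$ are in general, and whether Ax's theorem \cite{Ax} has an analogue.

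For the real exponential, such questions are tied to Tarski's problem: is there an algorithm that decides every first-order statement involving addition, multiplication and $\exp$? Macintyre and Wilkie \cite{MW} deduced a positive answer from Schanuel's conjecture. Mariaule \cite{Ma} deduced the corresponding result for $\Z_p$ from a $p$-adic Schanuel conjecture. In this article we solve the problem for $E$, with no hypothesis.

\subsection{Main results and outline}

Let $\Lv$ be the language of rings together with the relation $|x|\le|y|$. We write $\cO$ and $\m$ for the valuation ring and its maximal ideal, and we extend $E$ by zero outside $\m$. A \emph{coefficient field} is a subfield $\kappa\subset\cO$ with $\cO=\kappa+\m$.

\begin{theorem}\label{t:main}
Let $C$ be an algebraically closed field of characteristic $p$ that is complete for a nontrivial non-archimedean absolute value. Let $t$ be a nonzero element of $\m$ and let $\kappa$ be a coefficient field. Then the first-order theory of $C$ in the language $\Lv\cup\{E,t,\kappa\}$ is decidable. This theory depends only on $p$, and it is also the theory of the algebraic closure of $\F_p\LS{t}$.
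\end{theorem}

For example, one can decide the equality of any two elements that are defined from $t$ by nested use of field operations, $E$, its inverse, and solutions of exponential equations. One can also decide whether an arbitrary system of exponential equations and inequalities is solvable.

Our second theorem is a positive solution of Hilbert's tenth problem for exponential equations in power series over a finite field. Here $q$ is a power of $p$.

\begin{theorem}\label{t:H10}
There is an algorithm that, given $P_1,\dots,P_s\in\F_q[t,X_1,\dots,X_n,Y_1,\dots,Y_n]$, decides whether the system
\[
P_j\big(t,z_1,\dots,z_n,E(z_1),\dots,E(z_n)\big)=0\qquad(1\le j\le s)
\]
has a solution with $z_1,\dots,z_n\in t\F_q\PS{t}$.
\end{theorem}

When the coefficients are constant we can allow inequations and inequalities as well.

\begin{theorem}\label{t:exist}
The existential theory of $\F_q\LS{t}$ in the language $\Lv\cup\{E\}$, with constants for $\F_q$, is decidable.
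\end{theorem}

Without $E$, Theorem \ref{t:H10} follows from the work of Greenberg \cite{Gr}, and Theorem \ref{t:exist} is due to Anscombe and Fehm \cite{AF}. Quantifier elimination for algebraically closed valued fields with analytic functions is due to Lipshitz \cite{Li}; see also \cite{CL}. It uses an uncountable language and does not give an algorithm. In fact Theorem \ref{t:main} is false for a general computable power series in place of $E$. Take $f=\sum X^{p^{2e}+p^{2s+1}}$, summed over the pairs for which the $e$-th Turing machine halts after exactly $s$ steps. The Hasse derivative of $f$ of order $p^{2e}$ is definable, and it vanishes exactly when machine $e$ does not halt. So the proofs must use the arithmetic of $E$. They have three steps.

\paragraph{A Schanuel inequality.}
In \S\ref{s:schanuel} we bound $\trdeg\F_p(x,E(x))$ from below for every $x\in\m^n$, with an explicit correction for the functional equations of $E$. This is an inequality of the kind asked for in \cite{KM}. We start from the fact, proved there, that the higher logarithmic derivatives of $E$ are algebraic, and we determine the Galois action on them. The argument with differential forms is modelled on \cite{Ax}. For Ax--Schanuel statements about $p$-adic powers in characteristic $p$, to which Lemma \ref{l:rank} is related, see \cite{Ko,green}.

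\paragraph{Deciding identities.}
In \S\ref{s:identities} we close $E$ under ring operations, substitution and Weierstrass division, and we show that equality of the resulting series is decidable. This is the central step. By the Schanuel inequality, a true identity comes from an intersection of the expected dimension between an algebraic variety and the graph of $E$. Such an intersection persists when $E$ is truncated, and so it can be certified by a statement of algebra. The idea of turning a Schanuel inequality into certificates is from \cite{MW}, where they come from Newton's method. In characteristic $p$ the intersections need not be reduced, and we use a version of Rouch\'e's theorem instead. For differentially algebraic series in characteristic zero, an identity test compatible with Weierstrass division was given by van der Hoeven \cite{vdH}.

\paragraph{From identities to sentences.}
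In \S\ref{s:acvf} we take the true identities as axioms and show that they decide every sentence. The elimination of variables by Weierstrass preparation is the method of Denef and van den Dries \cite{DD}. We combine it with a lemma on extension of the coefficient field, which lets us avoid power series on closed discs. In \S\ref{s:local} we treat $\F_q\LS{t}$, using an approximation lemma and Kuhlmann's theory of tame fields \cite{Ku}.

\subsection{Further questions}

Our algorithms are unbounded searches. It would be interesting to bound their complexity, which would presumably require multiplicity estimates for $E$. We do not know whether the full theory of the Hahn field $\F_q\LS{t^{\Q}}$ with $E$ is decidable. Nor do we know whether a constant for $t$ can be allowed in Theorem \ref{t:exist}; without $E$, Denef and Schoutens \cite{DS} obtained this from resolution of singularities.

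\section{A Schanuel inequality for $E$}\label{s:schanuel}

Throughout, $k=\overline{\F}_p$ and $C$ is a field as in Theorem \ref{t:main}. We write $\partial^{(d)}$ for Hasse derivatives, $W$ for Witt vectors, $F$ for their Frobenius, and $[\,\cdot\,]$ for Teichm\"uller lifts. For a field $K$ of characteristic $p$ put
\[
\widehat K=\varprojlim K^\times/(K^\times)^{p^n}.
\]
This is a torsion-free $\Z_p$-module, written multiplicatively, and $\widehat K/\widehat K^{p^n}=K^\times/(K^\times)^{p^n}$. If $K'/K$ is separable algebraic, then $\widehat K\to\widehat{K'}$ is injective. We will often use that an algebraic element of $k\LS{X}$ is separable over $k(X)$.

\subsection{Higher derivatives and the Galois action}

Let $\tau=\sum_{n\ge0}[X]^{p^n}\in W(\F_p\PS{X})$. Since $\tau-F\tau=[X]$, the components of $\tau$ lie in the separable closure $\F_p(X)^s$. For $g\in\operatorname{Gal}(\F_p(X)^s/\F_p(X))$ put $\chi(g)=g\tau-\tau\in\Z_p$.

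\begin{lemma}\label{l:deriv}
\begin{enumerate}
\item The series $\partial^{(d)}E/E$ is algebraic over $\F_p(X)$, and an equation for it can be computed from $d$.
\item There are algebraic series $\cE_n\in1+X\F_p\PS{X}$ such that $E/\cE_n$ is a $p^n$-th power in $\F_p\PS{X}$. They define an element $\cE\in\widehat{\F_p(X)^s}$, and $g\cE=\cE\cdot X^{\chi(g)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T_j=\sum_{n\ge0}p^{nj}X^{p^n}$. Expanding $(1+h)^{p^n}$ as an exponential gives
\begin{equation}\label{e:taylor}
\sum_{d\ge0}A_dh^d:=\frac{E_p(X+Xh)}{E_p(X)}=\exp\Big(\sum_{j\ge0}T_j\frac{\log(1+h)^{j+1}}{(j+1)!}\Big).
\end{equation}
Thus $A_d\in\Z_p\PS{X}$ reduces to $\bar A_d=X^d\partial^{(d)}E/E$, and $A_d$ is an explicit polynomial in the $T_j$ with rational coefficients. For $j\ge1$, the series $T_j$ is a polynomial modulo every power of $p$. So we can compute $e$ and $Q\in\Z[X,T]$ with $p^eA_d\equiv Q(X,T_0)\bmod p^{e+1}$. The polynomials $Q_j=Q(X^{p^j},T-\sum_{i<j}X^{p^i})$ have bounded degree in $T$. Linear algebra therefore gives a relation $\sum c_jQ_j=0$ with $c_j\in\Z[X]$ not all divisible by $p$. As $Q_j(X,T_0)\equiv p^eA_d(X^{p^j})\bmod p^{e+1}$, we get $\sum\bar c_j\bar A_d^{\,p^j}=0$. This proves (1).

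Define $\cE_n^{-1}=\sum_{d<p^n}(-1)^d\bar A_d$. By Lucas's theorem, $\sum_{d<p^n}(-1)^dX^d\partial^{(d)}$ is the projection onto $\F_p\PS{X^{p^n}}$. So $E/\cE_n$ is a $p^n$-th power. The $p^n$-th root of $\cE_{n+1}/\cE_n$ is then an algebraic power series, and $\cE$ is defined.

Substitute $[X]$ for $X$ in \eqref{e:taylor} and work in the Witt vectors of an algebraic closure. Then $T_0$ becomes $\tau$, and the other $T_j$ become Galois invariant. Hence $g$ multiplies $\sum\bar A_dh^d$ by $(1+h)^{\chi(g)}$. The map $f\mapsto f(X+Xh)$ extends uniquely to a homomorphism $\mathcal T:\F_p(X)^s\to\F_p(X)^s\PS{h}$ that is the identity modulo $h$, and $\mathcal T$ commutes with $g$. An element $f$ is a $p^n$-th power exactly when $\mathcal Tf\equiv f\bmod h^{p^n}$. Now $\mathcal T\cE_n/\cE_n\equiv\sum\bar A_dh^d\bmod h^{p^n}$ and $\mathcal TX/X=1+h$. So $g\cE_n/(\cE_nX^a)$ is a $p^n$-th power for any integer $a\equiv\chi(g)\bmod p^n$.
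\end{proof}

\subsection{Independence of Artin--Schreier--Witt towers}

Call two nonzero elements $z,z'$ of an extension of $k$ \emph{equivalent} if $z'=\zeta z^{p^m}$ for some $\zeta\in k^\times$ and $m\in\Z$.

\begin{lemma}\label{l:towers}
Let $K$ be a finitely generated extension of $k$ and let $z_1,\dots,z_h\in K\setminus k$ be pairwise inequivalent. If $c_i\in W(k)$ and $\sum c_i[z_i]\in(1-F)W(K)$, then every $c_i$ is zero.
\end{lemma}

\begin{proof}
Suppose not, and discard the terms with $c_i=0$. The field $k\LS{s}$ has infinite transcendence degree over $k$, and its finite extensions are again Laurent series fields over $k$. So we can embed $K$ in $k\LS{s}$ in such a way that $z_1$ has a pole. Modulo the image of $1-F$ we may replace a term $c[z^p]$ by $F^{-1}(c)[z]$. We may therefore assume that no $z_i$ is a $p$-th power in $k\LS{s}$, that $z_i/z_j\notin k$ for $i\ne j$, and that $z_1$ has the largest pole order $r>0$. Write $u=\sum c_i[z_i]=w-Fw$.

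\emph{Step 1: expansions.} Let $\cM$ be the group of formal sums $\sum_{\alpha\in\Z[1/p]}f_\alpha s^\alpha$, with $f_\alpha\in W(k)$, whose support modulo each power of $p$ is bounded below. Let $\cA\subset\cM$ consist of the sums whose support modulo each power of $p$ also has bounded denominators. Then $\cA$ is a strict $p$-ring, so it is the ring of Witt vectors of the perfection of $k\LS{s}$, and $\cM$ is an $\cA$-module. Frobenius acts on both by $F(cs^\alpha)=F(c)s^{p\alpha}$. We say that $f$ has \emph{order} $\ge\gamma$ if $f_\alpha=0$ for $\alpha<\gamma$. Put $\theta f=\sum\alpha f_\alpha s^\alpha$. Then $\theta F=pF\theta$, and the Leibniz rule holds for those $f\in\cA$ with $\theta f\in\cM$.

Let $z\in k\LS{s}$ have valuation $v$, and choose a lift $\tilde z\in s^vW(k)\PS{s}^\times$. From $[z]=\lim(F^{-m}\tilde z)^{p^m}$ we see that $[z]$ has order $\ge v$ and that $\theta[z]\in\cM$. So $\ell(z)=[z]^{-1}\theta[z]\in\cM$ has order $\ge0$, and $\ell(zz')=\ell(z)+\ell(z')$. Since $F[z]=[z]^p$, we have $F\ell(z)=\ell(z)$. If $\ell(z)\in p\cM$, then $dz/ds=0$, so $z$ is a $p$-th power. It follows that $\ell(z_1)\notin p\cM$ and that the $\ell(z_i)$ are distinct.

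Choose a $\Z_p$-basis $\ell_1,\dots,\ell_e$ of $\cM\cap\sum\Q_p\ell(z_i)$ and write $\ell(z_i)=\sum_jb_{ij}\ell_j$. The vectors $b_i\in\Z_p^e$ are distinct, and we may assume that $b_{11}$ is a unit. The reductions $\bar\ell_j$ modulo $p$ are fixed by $F$ and independent over $\F_p$, hence independent over $k$.

\emph{Step 2: if $f_j\in\cA$ and $\sum f_j\ell_j$ has order $\ge\gamma$, then every $f_j$ has order $\ge\gamma$.} Remove from the $f_j$ all terms with exponent $\ge\gamma$. If something remains, divide by the largest possible power of $p$ and reduce modulo $p$. The $\bar f_j$ are then finite sums. Let $a_j\in k$ be their coefficients at the smallest exponent that occurs. The nonzero element $\sum a_j\bar\ell_j$ has order $\ge\epsilon$ for some $\epsilon>0$. But it is fixed by some $F^m$ with $m\ge1$, because $k=\overline{\F}_p$. This is impossible.

\emph{Step 3.} Since $u$ has order $\ge-r$, we have $w_{p^m\alpha}=F^m(w_\alpha)$ for $\alpha<-r/p$. The left side tends to zero, so $w$ has order $\ge-r/p$. For $\alpha\ne0$ we also have $w_{\alpha/p^m}\to0$, so $w_\alpha=\sum_{m\ge0}(F^mu)_\alpha$. For $P\in\Z_p[B_1,\dots,B_e]$ without constant term, put
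\[
S_P=\sum_{m\ge0}\sum_iP(p^mb_i)\,F^m(c_i[z_i])\in\cA .
\]
Then $\theta w=\sum_jS_{B_j}\ell_j$ and $\theta S_P=\sum_jS_{B_jP}\ell_j$. By Step 2 and induction on the degree, every $S_P$ has order $\ge-r/p$. Choose $Q\in\Z_p[B]$ that vanishes at $b_2,\dots,b_h$ but not at $b_1$. For $P=B_1^NQ$ we have
\[
S_P\equiv b_{11}^NQ(b_1)c_1[z_1]\pmod{p^N}.
\]
The coefficient of $s^{-r}$ in $[z_1]$ is a unit. So $p^N$ divides $Q(b_1)c_1$ for all $N$, a contradiction.
\end{proof}

\subsection{Infinitely $p$-divisible elements}

\begin{lemma}\label{l:rank}
Let $k\subset K\subset L$ be fields with $[K:K^p]=p^d$, $[L:L^p]=p^r$, $L=KL^p$ and $\bigcap_nL^{p^n}=k$. Then the kernel of $\widehat K\to\widehat L$ has rank at most $d-r$ over $\Z_p$.
\end{lemma}

\begin{proof}
Let $u_1,\dots,u_m$ be in the kernel. Let $K_n\subset L$ be obtained from $K$ by adjoining the $p^n$-th roots of representatives of the $u_i$ modulo $p^n$-th powers. Then $KK_{n+1}^p=K_n$. So the degrees $[K_{n+1}:K_n]$ are nondecreasing, and they are at most $p^m$. For large $n$, replace $K$ by $K_n$ and $u_i$ by its $p^n$-th root in $\widehat{K_n}$. This changes neither the hypotheses nor the rank of the module generated by the $u_i$. We may now assume $[K_n:K]=p^{ne}$ for all $n$.

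Renumber so that $\dlog u_1,\dots,\dlog u_e$ are linearly independent in $\Omega^1_K$. Their representatives $w_1,\dots,w_e$ are $p$-independent, so comparing degrees gives $K_n=K(w_1^{1/p^n},\dots,w_e^{1/p^n})$. Moreover
\begin{equation}\label{e:modular}
K_{n+1}\cap K^{1/p^n}=K_n .
\end{equation}
Indeed, an element of $K_{n+1}$ is $\sum_{0\le\beta_i<p}h_\beta w^{\beta/p^{n+1}}$ with $h_\beta\in K_n$, and its $p^n$-th power lies in $K$ only if $h_\beta=0$ for $\beta\ne0$.

Let $U\subset\widehat K$ be the submodule of elements that become $p^n$-th powers in $K_n$ for every $n$. It contains all the $u_i$. For $u\in U$, a representative modulo $p^n$-th powers lies in $K_n^{p^n}=K^{p^n}(w_1,\dots,w_e)$. Hence $\dlog u=\sum_{i\le e}a_i\dlog u_i$ with $a_i\in K_n^{p^n}\subset L^{p^n}$. The $a_i$ do not depend on $n$, so they lie in $k$. Applying the Cartier operator shows that they lie in $\F_p$. Thus $u=u_1^{a_1}\cdots u_e^{a_e}u'^{\,p}$ with integers $a_i$, and $u'\in U$ by \eqref{e:modular}. Iterating, we find that $u_1,\dots,u_e$ generate $U$ over $\Z_p$. Finally, $\dlog u_1,\dots,\dlog u_e$ lie in the kernel of the surjection $L\otimes_K\Omega^1_K\to\Omega^1_L$, so $e\le d-r$.
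\end{proof}

\subsection{The inequality}

The following finite data record the ways in which some of the equations $y_i=E(x_i)$ can imply the others.

\begin{definition}
A \emph{pattern} of length $n$ consists of a map $c:\{1,\dots,n\}\to\{1,\dots,h\}$, elements $\zeta_i\in k$, integers $m_i\ge0$, and a subgroup $\Gamma\subset\Z^n$. A point $(x,y)\in\m^n\times(1+\m)^n$ \emph{has this pattern} if $y^\nu=1$ for all $\nu\in\Gamma$ and there are $z_1,\dots,z_h\in\m$ with $x_i=(\zeta_iz_{c(i)})^{p^{m_i}}$. We put
\[
\pi_j(\lambda)=\sum_{c(i)=j}\lambda_ip^{m_i}[\zeta_i]\in W(k),\qquad
\Lambda=\{\lambda\in\Gamma\otimes\Z_p:\pi_j(\lambda)=0\text{ for all }j\}.
\]
A set $I\subset\{1,\dots,n\}$ is \emph{sufficient} if $\Lambda$ and the standard basis vectors indexed by $I$ span $\Q_p^n$.
\end{definition}

\begin{lemma}\label{l:sufficient}
It is decidable whether $I$ is sufficient for a given pattern. If it is, and if $(x,y)$ has the pattern and satisfies $y_i=E(x_i)$ for $i\in I$, then $y_i=E(x_i)$ for all $i$.
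\end{lemma}

\begin{proof}
After extending scalars to the field generated over $\Q_p$ by the $[\zeta_i]$, the span of $\Lambda$ is cut out in the span of $\Gamma$ by the $\pi_j$ and their Frobenius conjugates. So sufficiency is a rank condition on explicit matrices over a cyclotomic field.

The logarithm of $\prod_{c(i)=j}E_p([\zeta_i]X)^{\lambda_ip^{m_i}}$ is $\sum_lF^l(\pi_j(\lambda))X^{p^l}/p^l$. Reducing modulo $p$, we find
\begin{equation}\label{e:functional}
\pi_j(\lambda)=0\quad\Longrightarrow\quad\prod_{c(i)=j}E\big((\zeta_iX)^{p^{m_i}}\big)^{\lambda_i}=1 .
\end{equation}
Hence $\prod(y_i/E(x_i))^{\lambda_i}=1$ for $\lambda\in\Lambda$. The claim follows because $1+\m$ is a torsion-free $\Z_p$-module.
\end{proof}

Let $x\in\m^n$ be nonzero and $y=E(x)$. We define the \emph{exact pattern} of $(x,y)$. For $\Gamma$ take the group of all $\nu$ with $y^\nu=1$. For the $z_j$ take one $x_i$ from each equivalence class of nonzero coordinates, chosen so that all $m_i\ge0$. For $x_i=0$ take $\zeta_i=0$. Let $k\PS{x}$ be the image of $k\PS{X_1,\dots,X_n}$ in $C$ under evaluation at $x$.

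\begin{theorem}\label{t:schanuel}
With $\Lambda$ taken for the exact pattern,
\[
\trdeg_kk(x,E(x))\ \ge\ \dim k\PS{x}+n-\rank\Lambda .
\]
\end{theorem}

\begin{proof}
Let $L$ be the fraction field of $k\PS{x}$ and $r=\dim k\PS{x}$. Let $K_0=k(x,y)$, let $d$ be its transcendence degree, and let $K$ be its separable closure in $L$. Then $[K:K^p]=p^d$ and $L=KL^p$. As $k\PS{x}$ is finite over a power series ring in $r$ variables, $[L:L^p]=p^r$. Its normalization is a Noetherian local domain with residue field $k$, and an element of $\bigcap L^{p^n}$ has trivial divisor there. Subtracting its residue shows that $\bigcap L^{p^n}=k$.

By Lemma \ref{l:deriv}, the elements $u_i=y_i/\cE(x_i)\in\widehat K$ are trivial in $\widehat L$. By Lemma \ref{l:rank}, it suffices to show that every $\lambda\in\Z_p^n$ with $\prod u_i^{\lambda_i}=1$ lies in $\Lambda$. Indices with $x_i=0$ contribute nothing, and we omit them.

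Let $\tau_i\in W(K_0^s)$ be the value of $\tau$ at $x_i$, and put $\chi_i(g)=g\tau_i-\tau_i$ for $g\in\operatorname{Gal}(K_0^s/K_0)$. Applying $g$ to the relation gives $\prod x_i^{\lambda_i\chi_i(g)}=1$ in $\widehat{K_0^s}$. The group $G=K_0^\times/k^\times$ is free abelian, so $G\otimes\Z_p$ embeds in $\widehat{K_0^s}$. Choose $b:G\to\Z$ with $b(z_j)\ne0$ for all $j$. Then $\sum\lambda_ib(x_i)\chi_i=0$, so $\sum\lambda_ib(x_i)\tau_i\in W(K_0)$. Applying $1-F$ and using $[x_i]=F^{m_i}([\zeta_i][z_{c(i)}])$, we get
\[
\sum_jb(z_j)\pi_j(\lambda)[z_j]\in(1-F)W(K_0).
\]
By Lemma \ref{l:towers}, all $\pi_j(\lambda)$ vanish.

Fix $l$ and integers $\lambda_i'\equiv\lambda_i\bmod p^l$. By \eqref{e:functional}, the product $\prod_{c(i)=j}\cE_l((\zeta_iX)^{p^{m_i}})^{\lambda_i'}$ is the $p^l$-th power of an algebraic power series, whose value at $z_j$ lies in $K$. Thus $\prod\cE(x_i)^{\lambda_i}=1$ in $\widehat K$. It follows that $\prod y_i^{\lambda_i}=1$ in $\widehat K$, and therefore in $G\otimes\Z_p$. Since $k^\times\cap(1+\m)=\{1\}$, this means $\lambda\in\Gamma\otimes\Z_p$.
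\end{proof}

\section{Deciding identities between power series}\label{s:identities}

\subsection{The Weierstrass system generated by $E$}

Let $B$ be a domain of characteristic $p$ and write $\rho=(\rho_1,\dots,\rho_n)$. A series $f\in B\PS{\rho}$ is \emph{regular of degree $e$} if $f(0,\dots,0,\rho_n)$ has leading term $c\rho_n^e$ with $c\in B^\times$. Every $g$ can then be written uniquely as $g=qf+r$, with $r$ a polynomial in $\rho_n$ of degree less than $e$.

\begin{definition}
The rings $\cW_n(B)$, for $n\ge0$, form the smallest family with $B[\rho]\subset\cW_n(B)\subset B\PS{\rho}$ and $E\in\cW_1(B)$ that is closed under:
\begin{enumerate}
\item substitution of series without constant term;
\item taking the quotient $q$ in a Weierstrass division by a regular series.
\end{enumerate}
A \emph{term} is a finite expression that builds an element of $\cW_n(B)$ by these rules and the ring operations.
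\end{definition}

A homomorphism $B\to B'$ carries terms to terms, and every term is defined over a finitely generated subring. We call $B$ \emph{presented} if it is given by finitely many generators and relations over $\F_p$. The terms over a presented domain can be enumerated, and their coefficients can be computed.

The system is closed under inverting units, extracting the coefficient of a power of a variable, and Weierstrass preparation, since these are all instances of division and substitution. Let $\kappa$ be a field. Finitely many nonzero series over $\kappa$ become regular after a substitution $\rho_i\mapsto\rho_i+\rho_n^{c_i}$ $(i<n)$. So, by the usual induction on $n$, the ring $\cW_n(\kappa)$ is Noetherian and local with completion $\kappa\PS{\rho}$ (cf.\ \cite{DL}). In particular, every ideal of $\cW_n(\kappa)$ is contracted from $\kappa\PS{\rho}$.

\begin{theorem}\label{t:identity}
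There is an algorithm that, given a presented domain $B$ and a term $f$ over $B$, decides whether $f=0$.
\end{theorem}

We first reduce to terms over $k$. Using a separating transcendence basis $\xi$, we can compute an embedding of $B$ in $\F_p[\xi,Y,1/\Delta]/(H)$, where $H$ is irreducible, $H_Y\ne0$ and $0\ne\Delta\in\F_p[\xi]$. Choose a $k$-point $(\xi^0,Y^0)$ of $H=0$ where $\Delta H_Y\ne0$. Solving $H(\xi^0+\rho',Y)=0$ near $Y^0$ by Weierstrass division gives an injection $B\to\cW_{\dim B}(k)$. It carries the series $f$ to a series in $(\rho',\rho)$. Regular series remain regular of the same degree and division is unique, so the image is given by a computable term over $k$. It vanishes if and only if $f$ does.

For the rest of this section let $f\in\cW_N(k)$ with $N\ge1$, and fix $C$ with $|C^\times|=\mathbb R_{>0}$. We use Robinson's theorem \cite{Ro} that algebraically closed nontrivially valued fields eliminate quantifiers in $\Lv$. In particular the $\Lv(k)$-theory of $C$ is decidable.

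\subsection{Describing values by exponential equations}

A \emph{description} of a function $H:\m^N\to C^s$ is an $\Lv(k)$-formula $\phi(x,y,v)$, with $x$ and $y$ of the same length $n\ge N$, that has the following property. For each $a\in\m^N$ the set
\[
\{(x,v)\in\m^n\times C^s:\ (x_1,\dots,x_N)=a,\ \ \phi(x,E(x),v)\}
\]
is finite and nonempty, and $v=H(a)$ at all of its points. The \emph{$d$-jet} of $f$ at $a$ is the tuple of coefficients of $f(a+\epsilon)\in C\PS{\epsilon}$ in degrees at most $d$.

\begin{lemma}\label{l:describe}
From $d$ and a term $f$ over $k$ one can compute a description of the $d$-jet of $f$.
\end{lemma}

\begin{proof}
We induct on the term, for all $d$ at once. Polynomials are clear. For $E$, it suffices by Lemma \ref{l:deriv} to define the values of an algebraic series $A$ from its coefficients and a squarefree equation for it. Let $A_M$ be the part of $A$ of degree at most $M$. Substitute $A_M+X^MY$ in the equation and remove the largest power of $X$. As $A$ is a simple root, for large $M$ the result $H(X,Y)$ satisfies $H(0,0)=0\ne H_Y(0,0)$, and we can find such an $M$ by trial. Then $A(x)=A_M(x)+x^MY$, where $Y$ is the unique root of $H(x,Y)$ in $\m$.

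The jets of sums, products and composites are polynomials in the jets of the parts. In these cases we concatenate descriptions.

Now let $g=qf+r$, with $f$ regular of degree $e$, and write $a=(a',a_N)$. By Weierstrass preparation, $f(a',Y)$ has exactly $e$ zeros $b_1,\dots,b_e$ in $\m$, counted with multiplicity. That a tuple $b$ lists these zeros is a condition on $b$ and the $e$-jets of $f$ at the points $(a',b_i)$, and there are finitely many such tuples. Put $l=d+e+1$ and $R=C[\epsilon']/(\epsilon')^l$, and let $r^*\in R[Y]$ be the image of $r(a'+\epsilon',Y)$. By preparation and the Chinese remainder theorem, $r^*$ is the only polynomial of degree less than $e$ that equals $g$ in each of the local rings $R\PS{Y-b_i}/(f)$. In these rings the $el$-th power of the maximal ideal is zero. So this is a first-order condition on $r^*$ and the $el$-jets of $f$ and $g$ at the $(a',b_i)$. Finally, $f(a+\epsilon)$ has order at most $e$, so the congruence $qf\equiv g-r^*\bmod(\epsilon)^l$ determines the $d$-jet of $q$ at $a$. Combining the descriptions of $f$ and $g$ at $a$ and at the $(a',b_i)$ gives a description for $q$.
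\end{proof}

\subsection{Certificates of vanishing}

Fix a description $\phi(x,y,v)$ of the function $f$, with $x$ of length $n$. We use the maximum norm on tuples, and we write $E_M$ for the part of $E$ of degree less than $M$.

\begin{definition}
A \emph{certificate} consists of a pattern of length $n$, a sufficient set $I$, an irreducible closed subvariety $V\subset\mathbb A^{2n}_k$ with $\dim V\ge N+|I|$, and an integer $M\ge1$, for which the following holds. There are $P_0=(x^0,y^0)\in V(C)$ and $\varrho,\varepsilon\in(0,1)$ such that, with
\[
U=\{P\in V(C):|P-P_0|\le\varrho\},\qquad
\Phi(x,y)=\big((x_j-x^0_j)_{j\le N},\ (y_i-E_M(x_i))_{i\in I}\big),
\]
\begin{enumerate}
\item[(a)] every $(x,y)\in U$ lies in $\m^n\times(1+\m)^n$, has the pattern, and satisfies $\phi(x,y,0)$;
\item[(b)] $\max(\varrho,|x^0|)^M\le\varepsilon$ and $|\Phi(P_0)|\le\varepsilon$;
\item[(c)] $|\Phi(P)|>\varepsilon$ for all $P\in U$ with $|P-P_0|=\varrho$.
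\end{enumerate}
\end{definition}

The existence of $P_0,\varrho,\varepsilon$ is an $\Lv(k)$-sentence. So we can decide whether given data form a certificate. In the next proof we use basic facts on affinoid algebras from \cite{BGR}.

\begin{proposition}\label{p:certificate}
We have $f=0$ if and only if there is a certificate.
\end{proposition}

\begin{proof}
For $a\in\m^N$ put $\Phi^a(x,y)=\big((x_j-a_j)_{j\le N},\ (y_i-E(x_i))_{i\in I}\big)$.

Suppose there is a certificate, and let $|a_j-x_j^0|\le\varepsilon$ for $j\le N$. Put
\[
G_s=(1-s)(\Phi-\Phi(P_0))+s\Phi^a .
\]
By (b), $|G_s-\Phi|\le\varepsilon$ on $U$ for $|s|\le1$. Let $R$ be the affinoid algebra of $U\times\{|s|\le1\}$ modulo the $N+|I|$ components of $G_s$. It has the point $(P_0,0)$, and $U$ has pure dimension $\dim V$. So $\dim R\ge1$ by Krull's principal ideal theorem.

Let $Z_1,\dots,Z_{2n}$ be the coordinates of $P-P_0$, rescaled to the unit polydisc. By (c), $|Z_j|<1$ at every point of $R$. By the maximum principle the $Z_j$ are topologically nilpotent in $R$. Hence, for some $m$, each $Z_j^m$ is the image of an element of $C\langle s,Z\rangle$ of norm less than $1$. Successive approximation shows that the monomials in $Z$ with exponents less than $m$ generate $R$ over $C\langle s\rangle$. As $\dim R\ge1$, the finite map $C\langle s\rangle\to R$ is injective, so $R$ has a point with $s=1$. This is a zero $(x,y)\in U$ of $\Phi^a$. By (a) and Lemma \ref{l:sufficient} we have $y=E(x)$, and then $f(a)=0$. Thus $f$ vanishes on a polydisc, and $f=0$.

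Conversely, suppose $f=0$. Choose $a\in\m^N$ with multiplicatively independent absolute values $|a_1|,\dots,|a_N|$. Choose $x^0\in\m^n$ extending $a$ with $\phi(x^0,E(x^0),0)$, and let $V$ be the Zariski closure over $k$ of $P_0=(x^0,E(x^0))$. By Abhyankar's inequality \cite{Ab}, the rational rank of a valuation dominating a Noetherian local domain is at most the dimension of the domain. Hence $\dim k\PS{x^0}\ge N$. Take the exact pattern of $P_0$ and a sufficient set with $|I|=n-\rank\Lambda$. Theorem \ref{t:schanuel} gives $\dim V\ge N+|I|$.

A polynomial over $k$ either vanishes on $V$ or has constant absolute value near $P_0$. By quantifier elimination, every $\Lv(k)$-formula that holds at $P_0$ therefore holds near $P_0$ on $V$. So (a) holds for small $\varrho$. A zero $(x,y)\in U$ of $\Phi^a$ then satisfies $y=E(x)$ and $\phi(x,E(x),0)$. There are only finitely many of these, so after decreasing $\varrho$ the only one is $P_0$. The set of $P\in U$ with $|P-P_0|=\varrho$ is a finite union of affinoids, on each of which the components of $\Phi^a$ generate the unit ideal. So $|\Phi^a|>\varepsilon$ on this set for some $\varepsilon\in(0,1)$. For large $M$, conditions (b) and (c) follow.
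\end{proof}

\begin{proof}[Proof of Theorem \ref{t:identity}]
Search in parallel for a nonzero coefficient of $f$ and for a certificate. By Proposition \ref{p:certificate}, exactly one of the two searches succeeds.
\end{proof}

\section{Algebraically closed fields with $E$}\label{s:acvf}

\subsection{The axioms}

Enlarge $\Lv\cup\{E,t,\kappa\}$ by a function symbol $f(\beta,a)$ for each term $f\in\cW_n(B)$ over each presented domain $B$. Here $a$ is an $n$-tuple, and $\beta$ is a homomorphism $B\to\kappa$, given by the images of the generators. Let $T$ be the theory with the following axioms.
\begin{enumerate}
\item[(T1)] The field is an algebraically closed valued field of characteristic $p$, with $0<|t|<1$, and $\kappa$ is a coefficient field.
\item[(T2)] For $\beta:B\to\kappa$ and $a\in\m^n$, the rule $f\mapsto f(\beta,a)$ is a well-defined ring homomorphism $\cW_n(B)\to\cO$ that extends $\beta$ and sends $\rho_i$ to $a_i$.
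\item[(T3)] These homomorphisms are compatible with substitution and with homomorphisms $B\to B'$.
\item[(T4)] The function $E$ is given on $\m$ by the symbol for the series $E$, and is zero elsewhere.
\end{enumerate}
By Theorem \ref{t:identity}, the axioms can be enumerated by an algorithm. Every $C$ in Theorem \ref{t:main} is a model. So is the algebraic closure of $\F_p\LS{t}$, because each value $f(\beta,a)$ can be computed in a finite extension of $\F_p\LS{t}$.

Let $M$ be a model, with coefficient field $\kappa_M$. By (T3), the value $f(a)$ is well defined for $f\in\cW_n(\kappa_M)$ and $a\in\m^n$. It is congruent to $f(0)$ modulo $\m$.

\begin{definition}
A subfield $A\subset M$ is \emph{closed} if $\kappa_A=A\cap\kappa_M$ is algebraically closed, $\cO_A=\kappa_A+\m_A$, and $f(a)\in A$ for all $f\in\cW_n(\kappa_A)$ and $a\in\m_A^n$. Let $M'$ be a second model. An embedding of valued fields $\iota:A\to M'$ is \emph{analytic} if $\iota\kappa_A\subset\kappa_{M'}$ and $\iota(f(a))=(\iota f)(\iota a)$ for all such $f$ and $a$.
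\end{definition}

The image of an analytic embedding is closed and its inverse is analytic. Analytic embeddings preserve $E$ and the predicate $\kappa$.

\subsection{Extending analytic embeddings}

Fix a closed subfield $A\subset M$ and an analytic embedding $\iota:A\to M'$. Put $\kappa_0=\kappa_A$. We first enlarge the coefficient field.

\begin{lemma}\label{l:residue}
Let $\kappa_1$ be an algebraically closed field between $\kappa_0$ and $\kappa_M$, and extend $\iota|_{\kappa_0}$ to $\kappa_1\to\kappa_{M'}$. The values $f(a)$, for $f\in\cW_n(\kappa_1)$, $a\in\m_A^n$ and $n\ge0$, form the valuation ring of a closed subfield $A_1\supset A$ with $\kappa_{A_1}=\kappa_1$. The rule $f(a)\mapsto(\iota f)(\iota a)$ defines an analytic embedding of $A_1$ that extends $\iota$.
\end{lemma}

\begin{proof}
Let $0\ne f\in\cW_n(\kappa_1)$. We claim that
\begin{equation}\label{e:split}
f=\sum_jg_jf_j,\qquad f_j\in\cW_n(\kappa_0),\quad g_j\in\cW_n(\kappa_1),
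\end{equation}
with the $g_j(0)$ linearly independent over $\kappa_0$. Choose a finitely generated $\kappa_0$-algebra $B\subset\kappa_1$ with $f\in\cW_n(B)$. Each $\kappa_0$-homomorphism $\beta:B\to\kappa_0$ gives a specialization $f^\beta\in\cW_n(\kappa_0)$. For an ideal $\mathfrak c\subset\cW_n(\kappa_0)$, we have $f\in\mathfrak c\cW_n(\kappa_1)$ if and only if all $f^\beta$ lie in $\mathfrak c$. Indeed, both conditions can be tested modulo powers of $(\rho)$, where the equivalence is the Nullstellensatz. Let $f_1,\dots,f_s$ be a minimal set of generators of the ideal $\mathfrak a$ generated by the $f^\beta$. Then \eqref{e:split} holds for some $g_j$. Suppose $\sum c_jg_j(0)=0$ with $c_j\in\kappa_0$ not all zero. Then $f\in\mathfrak c\cW_n(\kappa_1)$ for the ideal $\mathfrak c=\{\sum h_jf_j:\sum c_jh_j(0)=0\}$, which is strictly smaller than $\mathfrak a$. This contradiction proves the claim.

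Now let $a\in\m_A^n$. Dividing by the largest of the $f_j(a)$, we can write $f_j(a)=b(c_j+a_j')$, with $b\in\cO_A$, $a'_j\in\m_A$, and $c_j\in\kappa_0$ not all zero. (If all $f_j(a)$ vanish, take $b=0$.) The series $G(\rho,\rho')=\sum g_j(\rho)(c_j+\rho'_j)$ has nonzero constant term, so it is a unit, and
\[
f(a)=b\,G(a,a'),\qquad(\iota f)(\iota a)=\iota(b)\,(\iota G)(\iota a,\iota a').
\]
The values $f(a)$ form a ring containing $\cO_A$ and $\kappa_1$. The first formula shows that each of its elements is an element of $\cO_A$ times a unit, so it is a valuation ring. The two formulas together show that $f(a)\mapsto(\iota f)(\iota a)$ is well defined, injective, and compatible with the valuations. The maximal ideal consists of the $f(a)$ with $f(0)=0$. So $A_1$ is closed and the embedding is analytic, by substitution.
\end{proof}

\begin{lemma}\label{l:transfer}
Let $\psi$ be an $\Lv$-formula with parameters in $A$, let $a\in\m_A^m$, and let $f$ be a tuple from $\cW_{m+n}(\kappa_0)$. The sentence $\exists\rho\in\m^n\ \psi(f(a,\rho))$ holds in $M$ if and only if its image under $\iota$ holds in $M'$.
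\end{lemma}

\begin{proof}
We induct on $n$. By quantifier elimination, $\psi$ is a Boolean combination of conditions $|P|\le|Q|$ with $P$ and $Q$ polynomials over $A$. This settles the case $n=0$. Let $n\ge1$. Scaling $P$ and writing its coefficients in $\kappa_0+\m_A$, we see that $P(f(a,\rho))$ is an element of $A$ times $g(a',\rho)$, for some series $g$ of the system over $\kappa_0$ and some tuple $a'$ from $\m_A$.

Write $g(x,\rho)=\sum g_\nu(x)\rho^\nu$. Let $\mathfrak b$ be the ideal of $\kappa_0\PS{x,\rho}$ generated by the terms $g_\nu\rho^\nu$, and let $\mathfrak n$ be the maximal ideal. For large $d$, the terms with $|\nu|<d$ generate $\mathfrak b$, and $\mathfrak n^d\cap\mathfrak b\subset\mathfrak n\mathfrak b$ by the Artin--Rees lemma. Since ideals are contracted from the completion,
\[
g=\sum_{|\nu|<d}g_\nu(x)\rho^\nu u_\nu(x,\rho)
\]
with $u_\nu$ in the system and $u_\nu(0)=1$. As before, write $g_\nu(a')=b(c_\nu+a''_\nu)$ with $b\in A$, $a''_\nu\in\m_A$, and $c_\nu\in\kappa_0$ not all zero. Put $G=\sum(c_\nu+x'_\nu)\rho^\nu u_\nu$. Then $g(a',\rho)=b\,G(a',a'',\rho)$ for all $\rho\in\m^n$, in both models. Moreover $G(0,0,\rho)\ne0$, as one sees from the terms of lowest degree.

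After a substitution $\rho_i\mapsto\rho_i+\rho_n^{c_i}$, which permutes $\m^n$, the finitely many series $G$ obtained in this way are regular. Each is a unit times a polynomial in $\rho_n$ with coefficients in the system, and the units take values of absolute value $1$. So $\rho_n$ now occurs only polynomially, and its quantifier can be absorbed in $\psi$. The same rewriting is valid in $M$ and in $M'$, and it reduces $n$ by one.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

We show that any two models $M,M'$ of $T$ satisfy the same sentences of $\Lv\cup\{E,t,\kappa\}$. This suffices: for each such sentence, a search through the consequences of $T$ will then find either the sentence or its negation.

We may assume that $M$ and $M'$ are $\aleph_1$-saturated. Consider the analytic embeddings $\iota:A\to M'$ with $A\subset M$ countable and closed, $t\in A$ and $\iota t=t$. We claim that they form a back-and-forth system.

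There is at least one. Identify the algebraic closures $k$ of $\F_p$ in the two models. Every nonzero $f\in\cW_1(k)$ is a power of $\rho_1$ times a unit. Hence the values $f(t)$ form the valuation ring of a closed subfield, and $f(t)\mapsto f(t)$ is an analytic embedding.

Now let $\iota:A\to M'$ be in the system and let $z\in M$. Choose a countable elementary substructure $A'\subset M$ containing $A$ and $z$; it is closed. As $\kappa_{M'}$ is uncountable and algebraically closed, $\iota|_{\kappa_A}$ extends to $\kappa_{A'}$. By Lemma \ref{l:residue} we may assume $\kappa_A=\kappa_{A'}$.

Take a variable $\rho_b$ for each $b\in\m_{A'}$. Consider the conditions $\rho_b\in\m$, together with all conditions $|f(a,\rho)|\le|g(a,\rho)|$ and $|f(a,\rho)|>|g(a,\rho)|$ that hold in $M$ for $\rho_b=b$. Here $a$ is from $\m_A$, and $f$ and $g$ are in the system over $\kappa_A$. By Lemma \ref{l:transfer}, the images of any finitely many of these conditions can be satisfied in $M'$. By saturation they can all be satisfied, say by $\rho_b=b^*$. The conditions include all equations $f(a,\rho)=0$ that hold in $M$. Therefore $c+b\mapsto\iota(c)+b^*$, for $c\in\kappa_A$ and $b\in\m_{A'}$, defines an analytic embedding of $A'$ that extends $\iota$. The other direction is symmetric. \qed

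\section{Equations over $\F_q\LS{t}$}\label{s:local}

In this section $\cW_n$ means $\cW_n(\F_q)$.

\subsection{Proof of Theorem \ref{t:H10}}

The following is a one-variable approximation theorem of the kind proved in \cite{Gr,DL}. We give a direct proof.

\begin{lemma}\label{l:approx}
Let $f_1,\dots,f_s\in\cW_{n+1}$. If the system $f_j(t,Z)=0$ has a solution $z\in(t\F_q\PS{t})^n$, then it has a solution in $(t\cW_1)^n$.
\end{lemma}

\begin{proof}
We induct on $n$, the case $n=0$ being trivial. The rings $\cW_n$ are closed under partial derivatives, which are coefficients of $f(\rho+\rho')$. They are also closed under taking $p$-th roots of $p$-th powers. Indeed, if $f=h(\rho_1^p,\dots,\rho_n^p)$, then $h$ is obtained as the remainder after successive divisions by $\rho_i^p-\rho_i'$, and it remains to apply the inverse Frobenius of $\F_q$ to its coefficients. Let $\mathfrak p$ be the prime ideal of all $g\in\cW_{n+1}$ with $g(t,z)=0$.

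Suppose first that $\mathfrak p$ is stable under all $\partial/\partial Z_i$. By the chain rule it is also stable under $\partial/\partial t$. Write $g\in\mathfrak p$ as $\sum_\mu(t,Z)^\mu g_\mu^p$, with $0\le\mu_i<p$. Each $g_\mu^p$ is obtained from $g$ by a polynomial in the variables and the partial derivatives. Hence $g_\mu\in\mathfrak p$. So $\mathfrak p=\mathfrak p^2$, which forces $\mathfrak p=0$. All the $f_j$ are then zero.

Otherwise, there is $g\in\mathfrak p$ for which the $(\partial g/\partial Z_i)(t,z)$ are not all zero. Let $e$ be the least of their orders, attained for $i=n$, say. Take $N>e$ and write $z=z^0+t^Nz'$, with $z^0\in(t\F_q[t])^n$ and $z'\in(t\F_q\PS{t})^n$. Taylor expansion at $z$ shows that $t^{-N-e}g(t,z^0+t^NZ')$ is a power series, regular of degree one in $Z_n'$. It is therefore a unit times $Z'_n-h(t,Z'_1,\dots,Z'_{n-1})$, with $h\in\cW_n$ and $h(0)=0$. Substituting $Z=z^0+t^NZ'$ and $Z_n'=h$ in the $f_j$ gives a solvable system in $n-1$ unknowns. We conclude by induction.
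\end{proof}

Given a system as in Theorem \ref{t:H10}, we run two searches. The first looks for an $N$ such that there is no solution modulo $t^N$. By compactness it succeeds exactly when there is no solution. The second runs through tuples of terms in $t\cW_1$ and tests, by Theorem \ref{t:identity}, whether they solve the system. By Lemma \ref{l:approx} it succeeds exactly when there is a solution. \qed

\subsection{Proof of Theorem \ref{t:exist}}

As in \cite{AF}, we pass through tame fields. Let $T_q^0$ be the $\Lv(\F_q)$-theory of tame valued fields of characteristic $p$ with residue field $\F_q$ and nontrivial divisible value group. Its models are perfect and henselian, and $\F_q\LS{t^\Q}$ is one of them. We use the following results of Kuhlmann \cite[Theorems 1.4 and 1.5, Lemma 3.7]{Ku}: the theory $T_q^0$ is recursively axiomatizable, complete and model complete, and a nontrivially valued, relatively algebraically closed subfield of a model is again a model. (Naming the elements of $\F_q$ preserves completeness, because the automorphisms of $\F_q$ extend to $\F_q\LS{t^\Q}$.)

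\begin{lemma}\label{l:open}
Let $M\models T_q^0$ and $v\in\cO^s$, with $\F_q(v)$ nontrivially valued. Let $V$ be the Zariski closure of $v$ over $\F_q$, and let $\psi$ be an $\Lv(\F_q)$-formula that holds at $v$. There is a nonzero $\delta\in\F_q[v]$ such that $\psi$ holds at every $v'\in V(M)$ with $|v'-v|\le|\delta|$.
\end{lemma}

\begin{proof}
The relative algebraic closure $M_0$ of $\F_q(v)$ in $M$ is an elementary submodel. By model completeness we may write $\psi(v)$ as $\exists w\,\psi_0(v,w)$ with $\psi_0$ quantifier-free, and we can choose a witness $w$ in $M_0$. Since $M$ is perfect, we may replace the variables $w$ by $p^e$-th powers and rewrite $\psi_0$ accordingly. So assume $w$ is separable over $\F_q(v)$. Apply Hensel's lemma to the minimal polynomial of a primitive element. It shows that each $v'\in V(M)$ close to $v$ lifts to a point $(v',w')$ close to $(v,w)$ on the Zariski closure of $(v,w)$. The formula $\psi_0$ holds at such points. Thus $\psi$ holds on a ball around $v$ in $V(M)$, and we can take its radius in $|M_0^\times|$. This group is the divisible hull of $|\F_q(v)^\times|$, and $\F_q[v]\subset\cO$. So some nonzero $\delta\in\F_q[v]$ is smaller than the radius.
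\end{proof}

Let $T_q$ consist of $T_q^0$ and the axioms (T2)--(T4) for the series in the rings $\cW_n$. By Theorem \ref{t:identity}, its axioms can be enumerated.

\begin{proposition}\label{p:exist}
Let $f$ be a tuple from $\cW_n$ and let $\psi$ be an $\Lv(\F_q)$-formula. If $\exists\rho\in\m^n\ \psi(f(\rho))$ holds in one model of $T_q$, then it holds in all of them.
\end{proposition}

\begin{proof}
We induct on $n$. The case $n=0$ is the completeness of $T_q^0$. Let $n\ge1$ and let $z$ be a witness in a model $M$. We may include $\rho_1$ in the tuple $f$. We claim that there are a nonzero $g\in\cW_n$ and a variety $V$ over $\F_q$, whose equations vanish identically on $f$, such that
\begin{equation}\label{e:ball}
\psi\text{ holds at every }v'\in V(M)\text{ with }|v'-f(z)|\le|g(z)| .
\end{equation}
If some nonzero $g$ vanishes at $z$, take this $g$ and let $V$ be affine space. Otherwise evaluation at $z$ is injective on $\cW_n$. In that case apply Lemma \ref{l:open} to $v=f(z)$, and take for $g$ the polynomial in $f$ with $g(z)=\delta$.

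After a change of variables, $g$ is a unit times a polynomial $D$ in $\rho_n$ that is regular. Let $\tilde f$ be the tuple of remainders of $f$ modulo $D$. In every model of $T_q$ we have $f(\rho)\in V$ and $|f(\rho)-\tilde f(\rho)|\le|D(\rho)|$ for all $\rho\in\m^n$. So the sentence
\[
\exists\rho\in\m^n\ \ \forall v'\in V\ \ \big(|v'-\tilde f(\rho)|\le|D(\rho)|\ \to\ \psi(v')\big)
\]
implies the given one in every model. It holds in $M$ by \eqref{e:ball}. As $\rho_n$ occurs in it only polynomially, it has the form considered in the proposition with $n-1$ in place of $n$. By induction it holds in every model.
\end{proof}

Every existential sentence of $\Lv(\F_q)\cup\{E\}$ is equivalent to one of the form $\exists\rho\in\m^n\ \psi(\rho,E(\rho))$. By Proposition \ref{p:exist}, $T_q$ proves either this sentence or its negation, and a search tells us which.

Let $M$ be the relative algebraic closure of $\F_q\LS{t}$ in $\F_q\LS{t^\Q}$. It is a model of $T_q^0$. It is a directed union of finite, totally ramified extensions of $\F_q\LS{t}$. These are complete, so $M$ is a model of $T_q$. Each of them is isomorphic to $\F_q\LS{t}$ as a valued $\F_q$-algebra, and such an isomorphism is continuous and therefore commutes with $E$. Hence $M$ and $\F_q\LS{t}$ have the same existential theory, and this theory is decidable. \qed

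\begin{thebibliography}{99}

\bibitem{Ab} S.~Abhyankar, On the valuations centered in a local domain, \emph{Amer. J. Math.} 78 (1956), 321--348.

\bibitem{AF} S.~Anscombe and A.~Fehm, The existential theory of equicharacteristic henselian valued fields, \emph{Algebra Number Theory} 10 (2016), 665--683.

\bibitem{Ax} J.~Ax, On Schanuel's conjectures, \emph{Ann. of Math.} 93 (1971), 252--268.

\bibitem{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean Analysis}, Springer, 1984.

\bibitem{CL} R.~Cluckers and L.~Lipshitz, Fields with analytic structure, \emph{J. Eur. Math. Soc.} 13 (2011), 1147--1223.

\bibitem{DD} J.~Denef and L.~van den Dries, $p$-adic and real subanalytic sets, \emph{Ann. of Math.} 128 (1988), 79--138.

\bibitem{DL} J.~Denef and L.~Lipshitz, Ultraproducts and approximation in local rings II, \emph{Math. Ann.} 253 (1980), 1--28.

\bibitem{DS} J.~Denef and H.~Schoutens, On the decidability of the existential theory of $\F_p\PS{t}$, in \emph{Valuation Theory and its Applications II}, Fields Inst. Commun. 33 (2003), 43--60.

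\bibitem{green} \emph{From Ax--Schanuel to green fields in positive characteristic}, preprint, arXiv:2612.38613 (2026).

\bibitem{Gr} M.~J.~Greenberg, Rational points in Henselian discrete valuation rings, \emph{Publ. Math. IH\'ES} 31 (1966), 59--64.

\bibitem{vdH} J.~van der Hoeven, Effective power series computations, \emph{Found. Comput. Math.} 19 (2019), 623--651.

\bibitem{Ko} P.~Kowalski, Ax--Schanuel condition in arbitrary characteristic, \emph{J. Inst. Math. Jussieu} 18 (2019), 1157--1213.

\bibitem{KM} J.~Kramer-Miller, Transcendence properties of the Artin--Hasse exponential modulo $p$, arXiv:2404.06968 (2024).

\bibitem{Ku} F.-V.~Kuhlmann, The algebra and model theory of tame valued fields, \emph{J. Reine Angew. Math.} 719 (2016), 1--43.

\bibitem{Li} L.~Lipshitz, Rigid subanalytic sets, \emph{Amer. J. Math.} 115 (1993), 77--108.

\bibitem{MW} A.~Macintyre and A.~J.~Wilkie, On the decidability of the real exponential field, in \emph{Kreiseliana}, A K Peters, 1996, 441--467.

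\bibitem{Ma} N.~Mariaule, $p$-adic exponential ring, $p$-adic Schanuel's conjecture and decidability, arXiv:1408.0900 (2014).

\bibitem{Ro} A.~Robinson, \emph{Complete Theories}, North-Holland, 1956.

\end{thebibliography}

\end{document}
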